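\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Uniqueness and nonuniqueness]{Uniqueness and nonuniqueness for singular elliptic equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Singular elliptic equations, Measure data, Renormalized solutions, Nonuniqueness}
\subjclass[2020]{35J75, 35R06, 35A02, 31C45}

\begin{abstract}
We consider renormalized solutions to $-\dv a(x,\nabla u)=fu^{-\beta}+\mu$ with zero Dirichlet data, where $a$ is a Leray--Lions field with $p$-growth and $\mu$ is a finite measure. We show that uniqueness fails, already for a Dirac mass and for variational operators arbitrarily close to the $p$-Laplacian. For $f=0$ this gives a negative answer to the uniqueness problem left open by Dal Maso, Murat, Orsina and Prignet. We also prove that uniqueness holds for every operator if $\mu$ does not charge the sets of finite $\Hs^{N-p}$ measure, and that this threshold is optimal for every $1<p\leqslant N$.
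\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be open and bounded, $N\geqslant2$, and let $1<p\leqslant N$ and $\beta>0$. We deal with the problem
\begin{equation}\label{P}
\begin{cases}\displaystyle
-\dv a(x,\nabla u)=\frac{f}{u^\beta}+\mu&\text{in $\Omega$,}\\
u=0&\text{on $\partial\Omega$,}
\end{cases}
\end{equation}
where $0\leqslant f\in L^1_{loc}(\Omega)$ and $\mu$ is a finite Radon measure. If $f\equiv0$, then $\mu$ and $u$ may change sign. Otherwise we assume that $\mu\geqslant0$, and we require that $u>0$ a.e. and $fu^{-\beta}\in L^1_{loc}(\Omega)$. The map $a$ is a \emph{Leray--Lions field}, that is, a Carath\'eodory map such that, for some $\lambda,\Lambda>0$,
\begin{equation}\label{LL}
\begin{gathered}
a(x,\xi)\cdot\xi\geqslant\lambda|\xi|^p,\qquad |a(x,\xi)|\leqslant\Lambda|\xi|^{p-1},\\
(a(x,\xi)-a(x,\zeta))\cdot(\xi-\zeta)>0\quad\text{for }\xi\neq\zeta .
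\end{gathered}
\end{equation}
It is \emph{variational} if it is the gradient in $\xi$ of a convex integrand. The model is $A(\xi):=|\xi|^{p-2}\xi$.

We write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ is \emph{diffuse}, namely it vanishes on the sets of zero $p$-capacity, and $\mu_s=\mu_s^+-\mu_s^-$ is concentrated on such a set. Let $T_k(t):=\max\{-k,\min\{t,k\}\}$. An a.e. finite function $u$ is a \emph{renormalized solution} to \eqref{P} if $T_k(u)\in W^{1,p}_{loc}(\Omega)$ for every $k>0$, if
\begin{equation}\label{R1}
\int_\Omega a(x,\nabla u)\cdot\nabla(h(u)\varphi)\,dx=\int_\Omega\frac f{u^\beta}h(u)\varphi\,dx+\int_\Omega h(u)\varphi\,d\mu_0
\end{equation}
for all compactly supported $h\in W^{1,\infty}(\R)$ and $\varphi\in W^{1,p}(\Omega)\cap L^\infty(\Omega)$, if
\begin{equation}\label{R2}
\lim_{n\to\infty}\frac1n\int_{\{n\leqslant\pm u<2n\}}a(x,\nabla u)\cdot\nabla u\,\varphi\,dx=\int_\Omega\varphi\,d\mu_s^\pm\qquad\forall\varphi\in C_b(\Omega),
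\end{equation}
and if the boundary condition holds in the following sense.

\begin{remark}\label{bc}
If $f\equiv0$ we ask that $T_k(u)\in W^{1,p}_0(\Omega)$ for every $k>0$. This gives one of the equivalent definitions in \cite[Section 2]{DMOP}. If $f\not\equiv0$ the energy may be infinite near $\partial\Omega$ and, in the spirit of \cite{CD,CS}, we only ask that
\[
T_k((u-\e)^+)\in W^{1,p}_0(\Omega)\qquad\text{for all }k,\e>0 .
\]
In both cases \eqref{R2} gives $\int_{\{1<|u|<k\}}|\nabla u|^p\leqslant Ck$. By the standard estimates in \cite{B6,DMOP}, $u$ is then finite quasi everywhere, $|u|^{p-1}$ and $|\nabla u|^{p-1}$ belong to $L^q_{loc}(\Omega)$ for $q<\frac N{N-1}$, and the equation holds in the sense of distributions.
\end{remark}

The semilinear equation $-\Delta u=fu^{-\beta}$ was studied in \cite{CRT,LM,BO}, among many other works. Its solutions may have infinite energy, so that the difference of two of them is not an admissible test function. Canino and Sciunzi \cite{CS} proved that the monotonicity of the equation forces uniqueness all the same. Quasilinear operators and measure data were considered later in \cite{CST,OP,DDO}, see the survey \cite{OPs}. For nonlinear operators, the uniqueness results there stop at diffuse measures.

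The obstruction is present even if $f\equiv0$. In this case solutions were constructed by approximation in \cite{BG}, and uniqueness was proved in \cite{B6} for integrable data and in \cite{BGO,KX} for diffuse data. Dal Maso, Murat, Orsina and Prignet \cite{DMOP} proved existence and stability of renormalized solutions for every measure and every Leray--Lions field, and left their uniqueness open. The same problem arises in nonlinear potential theory, where one asks whether a superharmonic function with zero boundary values is determined by its Riesz measure, see \cite{HKM,Kil,KKT}. There the field is also assumed to be homogeneous:
\begin{equation}\label{H}
a(x,t\xi)=|t|^{p-2}t\,a(x,\xi)\qquad\text{for }t\neq0 .
\end{equation}
Partial results for concentrated measures concern the $p$-Laplacian with a Dirac mass \cite{KV}, the case $p=N$ \cite{GIS,DHM}, and pairs of solutions which are a priori close to each other, for instance with bounded difference \cite[Section 10]{DMOP}, \cite{Gu}. They rely on further structure conditions, of the type
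\begin{align}
(a(x,\xi)-a(x,\zeta))\cdot(\xi-\zeta)&\geqslant c\,(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2,\label{M}\\
|a(x,\xi)-a(x,\zeta)|&\leqslant C(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|.\label{L}
\end{align}
The known examples of nonuniqueness lie outside this setting. The pathological solutions of Serrin \cite{Se} are not renormalized, and the nonunique Green functions in \cite{BBEZ} belong to the theory on metric spaces, where the energy need not be strictly convex.\\

\noindent We show that the answer to the uniqueness problem is negative. Let $B$ denote the unit ball.

\begin{theorem}\label{main}
Let $1<p<N$, $\Omega=B$, $\mu=\delta_0$ and $\e_0>0$. There exist variational, rotation invariant Leray--Lions fields with
\[
|a(x,\xi)-A(\xi)|\leqslant\e_0|\xi|^{p-1},
\]
of each of the following two kinds.
\begin{itemize}
\item[(i)] The field satisfies \eqref{H} and \eqref{L}. For every $\beta>0$ and every bounded $f\geqslant0$, including $f\equiv0$, problem \eqref{P} has infinitely many renormalized solutions.
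\item[(ii)] The field is continuous on $\overline B\times\R^N$ and satisfies \eqref{M}. For $f\equiv0$, problem \eqref{P} has infinitely many renormalized solutions whose differences are bounded.
\end{itemize}
\end{theorem}

Thus neither \eqref{M} nor \eqref{L} suffices alone, and by (i) the Green function is not unique in the framework of \cite{HKM}. Solutions obtained as limits of approximations are not unique either, see Remark \ref{sola}.

The simplest example can be checked by hand. Let $N=3$, $p=2$, $r=|x|$, $\theta=x/r$, and
\[
a(x,\xi)=\xi-\frac{\theta}{r^2}\,T_2\Big(\big[1-(4-2r)(\xi\cdot\theta+r^{-2})\big]^+\Big).
\]
Then $a(x,\xi)-\xi$ is monotone in $\xi$ and $|a(x,\xi)|\leqslant5|\xi|$. For every $y\in\R^3$ with $|y|\leqslant\frac14$, the function
\[
u_y(x)=\Big(\frac1{|x|}-1\Big)(1+y\cdot x)
\]
solves $-\dv a(x,\nabla u_y)=8\pi\delta_0$ in $B$, and it is a renormalized solution by Lemma \ref{ren} below.

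It is then natural to ask for which data \eqref{LL} alone implies uniqueness. It turns out that the threshold is given by Hausdorff measure rather than by capacity.

\begin{theorem}\label{unique}
Let $1<p\leqslant N$ and assume that
\begin{equation}\label{cond}
|\mu|(E)=0\quad\text{for every Borel set }E\subset\Omega\text{ with }\Hs^{N-p}(E)<\infty .
\end{equation}
Then, for every Leray--Lions field, \eqref{P} has at most one renormalized solution.
\end{theorem}

Sets of finite $\Hs^{N-p}$ measure have zero $p$-capacity, so that \eqref{cond} holds for all diffuse measures. It also holds for some concentrated ones, such as Cantor measures with $\mu(B_r(x))\approx r^{N-p}|\log r|^{1-p}$ on their support. For $p=N$ it just says that $\mu$ has no atoms. For the Laplacian and $\mu=0$ we recover the result of \cite{CS}. The next theorem shows that ``finite'' cannot be replaced by ``zero'' in \eqref{cond}.

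\begin{theorem}\label{sharp}
Let $1<p\leqslant N$ and $f\equiv0$. There exist a smooth bounded domain $\Omega$, a compact set $E\subset\Omega$ with $0<\Hs^{N-p}(E)<\infty$, a measure $\mu$ comparable to $\Hs^{N-p}|_E$ and a variational Leray--Lions field, such that \eqref{P} has two distinct renormalized solutions. If $p=N$ one can take $\Omega=B$ and $E=\{0\}$.
\end{theorem}

We do not claim that every measure violating \eqref{cond} admits such a field. Our examples also say nothing about fields that satisfy both \eqref{M} and \eqref{L}, such as $A$ itself.

The three theorems come from one observation. If $u$ and $v$ are solutions with $f\equiv0$, then $J=a(x,\nabla u)-a(x,\nabla v)$ is divergence free, and $u-v$ increases along its flow lines. This is possible if the lines enter a singular point from some directions and leave it in others, with a lower value of $u-v$. For this to happen $u-v$ has to oscillate at all small scales, which \eqref{cond} prevents.\\

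In Section \ref{s2} we prove Theorem \ref{main}. In Section \ref{s3} we prove Theorem \ref{unique} and point out its consequence for symmetry. Section \ref{s4} contains the proof of Theorem \ref{sharp}. Throughout, $h_n(t):=\min\{1,(2-|t|/n)^+\}$.

\section{Proof of Theorem \ref{main}}\label{s2}

All our examples will be recognized as renormalized solutions by means of the following lemma.

\begin{lemma}\label{ren}
Let $f$ be bounded, and let $\mu\geqslant0$ be supported in a compact set $E\subset\Omega$ of zero $p$-capacity. Let $u:\overline\Omega\to[0,\infty]$ be continuous, with $\{u=0\}=\partial\Omega$ and $\{u=\infty\}=E$. Assume that $u\in W^{1,p}_{loc}(\Omega\setminus E)$, that $a(x,\nabla u)\in L^1_{loc}(\Omega)$, and that the equation in \eqref{P} holds in the sense of distributions. Then $u$ is a renormalized solution.
\end{lemma}

\begin{proof}
By density, we may test the equation with any compactly supported function in $W^{1,p}(\Omega)$ which is smooth near $E$. Since $h(u)\varphi$ vanishes near $E$, we get \eqref{R1}. For smooth $\varphi$, the test function $(1-h_n(u))\varphi$ gives
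\[
\frac1n\int_{\{n\leqslant u<2n\}}a(x,\nabla u)\cdot\nabla u\,\varphi=\int\varphi\,d\mu+\int(1-h_n(u))\big(fu^{-\beta}\varphi-a(x,\nabla u)\cdot\nabla\varphi\big),
\]
and the last integral tends to zero. The densities on the left are nonnegative and supported in a fixed compact set, so \eqref{R2} follows. Finally, $T_k((u-\e)^+)$ has compact support and is constant near $E$, hence it belongs to $W^{1,p}_0(\Omega)$. If $f\equiv0$, using it as a test function we bound its energy by $k\mu(E)/\lambda$. Letting $\e\to0$ we obtain $T_k(u)\in W^{1,p}_0(\Omega)$.
\end{proof}

In the rest of the section $r=|x|$, $\theta=x/r$ and $\alpha:=\frac{N-p}{p-1}>0$.

\begin{proof}[\underline{Proof of Theorem \ref{main} (i)}]
\emph{Step 1: the field.} Given a small $\e>0$, let $m$ be a smooth convex function with $m(t)=\max\{1,t\}$ for $|t-1|\geqslant\e/2$, and set
\[
H(x,\xi):=(1-\e)|\xi|\;m\Big(\frac{|\xi\cdot\theta|}{(1-\e)|\xi|}\Big).
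\]
The function $(s,t)\mapsto t\,m(s/t)$ is convex and nondecreasing in each variable. Therefore $H(x,\cdot)$ is a norm, smooth away from the origin, and $(1-\e)|\xi|\leqslant H\leqslant|\xi|$. For $0<\delta\leqslant\e$ we define
\[
a(x,\xi):=\frac1pD_\xi\big(H(x,\xi)^p+\delta r|\xi|^p\big).
\]
This field is rotation invariant and satisfies \eqref{LL}, \eqref{H} and \eqref{L}. Locally uniform convergence of convex $C^1$ functions to a $C^1$ limit implies that of their gradients. Hence we can fix $\e$ so that $|a-A|\leqslant\e_0|\xi|^{p-1}$. We have
\begin{equation}\label{cone}
a(x,\xi)=|\xi\cdot\theta|^{p-2}(\xi\cdot\theta)\,\theta+\delta rA(\xi)\qquad\text{if }|\xi\cdot\theta|>(1-\tfrac\e2)|\xi| .
\end{equation}
Multiplying $u$ by a positive constant multiplies $\mu$ and $f$ by positive constants. So it is enough to treat $\mu=|S^{N-1}|\delta_0$, for all bounded $f\geqslant0$.

\emph{Step 2: barriers.} Choose $\kappa\in(0,p-1)$ with $\beta(1-\frac\kappa{p-1})\leqslant\kappa$. For $K\geqslant1$ let
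\[
\phi_-(r):=1-\frac r2,\qquad\phi_+(r):=1+\frac{Kr}{(1-r)^\kappa},\qquad W_\pm(r):=\int_r^1\big(\phi_\pm(s)s^{1-N}\big)^{\frac1{p-1}}ds .
\]
Then $\phi_\pm\leqslant2|\phi_\pm'|$, $0<W_-\leqslant W_+$ in $(0,1)$, and $\alpha r^\alpha W_\pm(r)\to1$ as $r\to0$. Moreover $\phi_+'\geqslant K(1-r)^{-\kappa}$, and $W_+\geqslant c(1-r)^{1-\kappa/(p-1)}$ with $c$ independent of $K$. We can thus fix $K$ so that
\begin{equation}\label{K}
f\,(W_+/2)^{-\beta}\leqslant\tfrac14\phi_+' .
\end{equation}
Since $\alpha>0$, the quotients $W_\pm/(r|W_\pm'|)$ are bounded on $(0,1)$ by some $Q$.

Let $g\in C^2(S^{N-1})$ be such that $(1+Q)\|g-1\|_{C^2}$ is small, depending only on $N,p,\e$. In particular $g\geqslant\frac12$ and $g^{p-1}\geqslant\frac12$. Set $w_\pm:=g(\theta)W_\pm(r)$. Then $\nabla w_\pm$ lies in the cone of \eqref{cone}, and
\[
\tfrac12|W_\pm'|\leqslant|\nabla w_\pm|\leqslant2|W_\pm'|,\qquad|D^2w_\pm|\leqslant C(N,p)\,|W_\pm'|\Big(\frac1r+\frac{|\phi_\pm'|}{\phi_\pm}\Big).
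\]
It follows that $|\dv(rA(\nabla w_\pm))|\leqslant C_0r^{1-N}|\phi_\pm'|$ with $C_0=C_0(N,p)$. We choose $\delta:=\min\{\e,1/(4C_0)\}$, which does not depend on $f$ or $\beta$. By \eqref{cone},
\[
-\dv a(x,\nabla w_\pm)=g^{p-1}r^{1-N}\phi_\pm'-\delta\dv(rA(\nabla w_\pm))\qquad\text{in }B\setminus\{0\}.
\]
Together with \eqref{K}, this gives
\[
-\dv a(x,\nabla w_-)\leqslant0,\qquad-\dv a(x,\nabla w_+)\geqslant\tfrac14\phi_+'\geqslant fw_+^{-\beta}.
\]

\emph{Step 3: the solutions.} In the annulus $\{\frac1j<r<1-\frac1j\}$ we solve, by convex minimization,
\[
-\dv a(x,\nabla u_j)=f\max\{u_j,w_-\}^{-\beta},
\]
with boundary values $w_-$. The comparison principle for finite energy solutions gives $w_-\leqslant u_j\leqslant w_+$. On compact subsets of $B\setminus\{0\}$ the data are bounded and the field satisfies \eqref{M} and \eqref{L}. By the usual local estimates, a subsequence converges, locally uniformly and in $W^{1,p}_{loc}$, to a solution $u$ of $-\dv a(x,\nabla u)=fu^{-\beta}$ in $B\setminus\{0\}$. Since $w_-\leqslant u\leqslant w_+$, the function $u$ vanishes continuously on $\partial B$, and
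\begin{equation}\label{prof}
\alpha r^\alpha u(r\theta)\to g(\theta)\qquad\text{uniformly as }r\to0 .
\end{equation}

Caccioppoli's inequality gives $\int_{B_{2r}\setminus B_r}|\nabla u|^{p-1}\leqslant Cr$ for small $r$. Hence $a(x,\nabla u)\in L^1_{loc}(B)$ and, by a cutoff at the origin,
\[
-\dv a(x,\nabla u)=fu^{-\beta}+c\,\delta_0\qquad\text{in }B
\]
for some $c\in\R$. By Step 2, $-\dv a(x,\nabla w_-)$ is the sum of an integrable function and of $c_g\delta_0$, where $c_g:=\int_{S^{N-1}}g^{p-1}$.

We claim that $c=c_g$. Given $0<t<1$, let $\psi_k:=T_1((u-tw_--k)^+)$. By \eqref{prof}, $\psi_k=1$ near the origin, and its support shrinks to the origin as $k\to\infty$. Thus
\[
0\leqslant\int_B\big(a(x,\nabla u)-a(x,t\nabla w_-)\big)\cdot\nabla\psi_k\,dx\longrightarrow c-t^{p-1}c_g .
\]
For $t>1$, the functions $T_1((tw_--u-k)^+)$ give $c\leqslant t^{p-1}c_g$ in the same way. The claim follows letting $t\to1$.

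By Lemma \ref{ren}, every $g$ close to $1$ in $C^2$ with $c_g=|S^{N-1}|$ yields a renormalized solution to the same problem. By \eqref{prof} these solutions are all different.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{main} (ii)}]
For a unit vector $e$ and a small $\eta>0$ let
\[
u_e(x):=\frac{r^{-\alpha}-1}\alpha+\eta(1-r)\,e\cdot\theta .
\]
Then $u_e>0$ in $B$ and $-\partial_ru_e=P(r)+\eta\,e\cdot\theta$, where $P(r):=r^{-1-\alpha}$, so that $P^{p-1}=r^{1-N}$. By rotation invariance
\[
r^{N-1}\dv A(\nabla u_e)=D(r,e\cdot\theta)\qquad\text{in }B\setminus\{0\},
\]
with a function $D$ independent of $e$.

Near $\{|y|=1\}$, the function $y\mapsto r^\alpha u_e(ry)$ is, up to a constant, a perturbation of size $C\eta r^\alpha$ in $C^4$ of $|y|^{-\alpha}/\alpha$. The latter is $p$-harmonic with nonvanishing gradient. Therefore $\theta\mapsto D(r,e\cdot\theta)$ has norm at most $C\eta r^{\alpha-1}$ in $C^2(S^{N-1})$. Its gradient vanishes at $\pm e$, and so
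\[
|D(r,t)|+|\partial_tD(r,t)|\leqslant C\eta r^{\alpha-1}\qquad\text{for }|t|<1 .
\]
Let $\e:=2^{-p-1}\e_0$. Since $\alpha>0$, for $\eta<\frac12$ small enough the function
\[
\phi(r,t):=\e(2+t)+\int_0^rD(s,t)\,ds,\qquad|t|\leqslant1,
\]
is increasing in $t$ and satisfies $0\leqslant\phi\leqslant4\e$.

We define $\Phi(r,\cdot)$ as the odd continuous function which vanishes on $[0,P/2]$, is affine on $[P/2,P-\eta]$, satisfies $\Phi(r,P+\eta t)=\phi(r,t)$ for $|t|\leqslant1$, and is constant on $[P+\eta,\infty)$. It is nondecreasing. Set
\[
a(x,\xi):=A(\xi)+r^{1-N}\Phi(r,\xi\cdot\theta)\,\theta,\qquad a(0,\xi):=A(\xi).
\]
The added term is the gradient of a convex function of $\xi$, so $a$ is variational and satisfies \eqref{M}. This term vanishes for $|\xi|\leqslant P/2$. Hence it is bounded by $\e_0|\xi|^{p-1}$, and $a$ is continuous also at $x=0$. By construction
\[
a(x,\nabla u_e)=A(\nabla u_e)-r^{1-N}\phi(r,e\cdot\theta)\,\theta
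\]
is divergence free in $B\setminus\{0\}$. Computing its flux through small spheres we find
\[
-\dv a(x,\nabla u_e)=c\,\delta_0,\qquad c:=(1+2\e)|S^{N-1}|,
\]
for every $e$. Lemma \ref{ren} applies, and the differences $u_e-u_{e'}$ are bounded. To normalize the mass, we replace $a$ by $c^{-1}a(x,c^{1/(p-1)}\xi)$ and $u_e$ by $c^{-1/(p-1)}u_e$.
\end{proof}

\begin{remark}\label{sola}
Let $u$ be as in Lemma \ref{ren}, with $f\equiv0$. Taking in \eqref{R1} functions $h$ that decrease from $1$ to $0$ near $k$, we see that $\mu_k:=-\dv a(x,\nabla T_k(u))$ is a nonnegative measure on the compact set $\{u=k\}$. It belongs to $W^{-1,p'}(\Omega)$, and $\mu_k\rightharpoonup\mu$. Finite energy solutions depend continuously on the datum in $W^{-1,p'}(\Omega)$. So, mollifying $\mu_k$, we obtain $u$ as the a.e. limit of finite energy solutions with smooth nonnegative data converging weakly to $\mu$. In particular the limit in the scheme of \cite{BG} may depend on the approximation.
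\end{remark}

\section{Proof of Theorem \ref{unique}}\label{s3}

Let $u$ and $v$ be renormalized solutions to \eqref{P}. We consider the locally finite measure
\[
\omega:=|\mu|+f(u^{-\beta}+v^{-\beta})\,dx .
\]
We fix $\tau>0$ so small that the exponents $\gamma:=(1+\tau)(p-1)$ and $\gamma^*:=(p-1-\tau)\frac N{N-1}$ satisfy
\begin{equation}\label{exp}
\gamma<p,\qquad\gamma<\frac{(1+\tau)\gamma}{p-\gamma}\leqslant\gamma^* .
\end{equation}
For balls $B_r\Subset\Omega$ with a given center we set
\[
\Theta(r):=r^{p-N}\omega(B_r),\qquad\E_u(r):=\inf_{k\in\R}\Big(\frac1{|B_r|}\int_{B_r}|u-k|^\gamma dx\Big)^{1/\gamma}.
\]
The first lemma is a variant of classical estimates, and its test function is taken from \cite{KM}. We include a proof, since here $\mu$ is signed and only \eqref{LL} is available.

\begin{lemma}\label{decay}
There exist $\kappa\in(0,\frac14)$ and $C$, depending only on $N,p,\lambda,\Lambda$, such that
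\begin{align}
\Big(\frac1{|B_{r/2}|}\int_{B_{r/2}}|\nabla u|^\gamma dx\Big)^{1/\gamma}&\leqslant\frac Cr\Big(\E_u(r)+\Theta(r)^{\frac1{p-1}}\Big),\label{grad}\\
\E_u(\kappa r)&\leqslant\frac12\E_u(r)+C\,\Theta(r)^{\frac1{p-1}}.\label{osc}
\end{align}
The same holds for $v$.
\end{lemma}

\begin{proof}
Let $k\in\R$, $\delta>0$, $s:=(\pm u-k)^+$, and let $\eta\in C^1_c(B_r)$ with $0\leqslant\eta\leqslant1$. The function $\phi(s):=\int_0^s(1+t/\delta)^{-1-\tau}dt$ is bounded by $C\min\{s,\delta\}$. We use $\pm\phi(s)h_n(u)\eta^p$ in \eqref{R1}, apply Young's inequality, and let $n\to\infty$ using \eqref{R2}. This gives
\begin{equation}\label{cacc}
\int\frac{|\nabla s|^p\eta^p}{(1+s/\delta)^{1+\tau}}\leqslant C\int\min\{s^p,\delta^{p-\gamma}s^\gamma\}|\nabla\eta|^p+C\delta\,\omega(B_r).
\end{equation}
We only use this family of inequalities. It is invariant under addition of constants to $u$ and, rescaling $\omega$, under dilations and multiplication of $u$ by constants. So we may assume that $r=1$ and that the infimum in $\E_u(1)$ is attained at $k=0$.

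Let $W:=(1+s/\delta)^{(p-1-\tau)/p}-1$. The left hand side of \eqref{cacc} is a constant multiple of $\delta^p\int|\nabla W|^p\eta^p$, and $W^p\leqslant(s/\delta)^\gamma$. Sobolev's inequality for $\eta W$ yields
\begin{equation}\label{sob}
\Big(\int_{\{s>\delta,\ \eta=1\}}(s/\delta)^{\gamma^*}\Big)^{\frac{N-1}N}\leqslant C\int(s/\delta)^\gamma|\nabla\eta|^p+C\delta^{1-p}\omega(B_1).
\end{equation}
If $\E_u(1)\leqslant1$ and $\omega(B_1)\leqslant1$, the choice $k=0$, $\delta=1$ bounds $|u|^{\gamma^*}$ and $|\nabla u|^p(1+|u|)^{-1-\tau}$ in $L^1_{loc}(B_1)$. H\"older's inequality and \eqref{exp} now give \eqref{grad}.

To prove \eqref{osc}, consider first a function $w$ that satisfies \eqref{cacc} with $\omega=0$, and such that $\int_{B_1}|w|^\gamma\leqslant|B_1|$. By \eqref{sob}, for $\rho<\rho'<1$,
\[
\int_{B_\rho}\big((\pm w-k-\delta)^+\big)^\gamma\leqslant C\delta^\gamma\Big(\frac{\delta^{-\gamma}}{(\rho'-\rho)^p}\int_{B_{\rho'}}\big((\pm w-k)^+\big)^\gamma\Big)^{\frac N{N-1}} .
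\]
De Giorgi's iteration gives $|w|\leqslant C$ in $B_{1/2}$. Letting $\delta\to\infty$ in \eqref{cacc}, we see that $w$ belongs to a homogeneous De Giorgi class in $B_{1/2}$. It therefore satisfies a uniform H\"older estimate in $B_{1/4}$, see \cite[Chapter 7]{Gi}. We fix $\kappa$ such that $\E_w(\kappa)\leqslant\frac14$ for all such $w$.

We claim that there is $\e_1>0$ such that $\E_u(1)=1$ and $\omega(B_1)\leqslant\e_1$ imply $\E_u(\kappa)\leqslant\frac12$. If not, we find normalized counterexamples $u_j$ with $\omega_j(B_1)\to0$. Their truncations are bounded in $W^{1,p}_{loc}$, and $|u_j|^{\gamma^*}$ is bounded in $L^1_{loc}$. So a subsequence converges a.e. and in $L^\gamma_{loc}(B_1)$ to some $w$. By weak lower semicontinuity of $\int|\nabla W|^p\eta^p$, the limit satisfies \eqref{cacc} with $\omega=0$. Hence $\limsup\E_{u_j}(\kappa)\leqslant\frac14$, a contradiction.

The claim gives \eqref{osc} when $\Theta(1)\leqslant\e_1\E_u(1)^{p-1}$. In the opposite case we have $\E_u(\kappa)\leqslant\kappa^{-N/\gamma}\E_u(1)\leqslant C\Theta(1)^{1/(p-1)}$.
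\end{proof}

Now we fix $\e>0$ and set
\[
z:=u-v,\qquad J:=a(x,\nabla u)-a(x,\nabla v),\qquad F:=f(u^{-\beta}-v^{-\beta}),
\]
\[
S(t):=T_1((t-\e)^+),\qquad D:=S'(z)J\cdot\nabla z\geqslant0,\qquad H_n:=h_n(u)h_n(v).
\]
From now on $n$ runs through the powers of $2$. For $\varphi\in C^1_c(\Omega)$, the function $S(z)H_n\varphi$ is admissible in \eqref{R1} for both solutions, because $z$ can be replaced in it by $T_{2n}(u)-T_{2n}(v)$. When we subtract the two equations the terms with $\mu_0$ cancel, and we get
\begin{equation}\label{id}
\int_\Omega H_n\big(D\varphi+S(z)J\cdot\nabla\varphi-S(z)F\varphi\big)\,dx=R_n(\varphi):=-\int_\Omega\varphi\,S(z)J\cdot\nabla H_n\,dx .
\end{equation}
The next lemma takes care of the boundary. The use of a cutoff in $W^{1,p}_0(\Omega)$ to control the energy of a solution where it is small is borrowed from \cite{GMM}.

\begin{lemma}\label{bdry}
We have $S(z)H_n\in W^{1,p}_0(\Omega)$, and $R_n(\varphi)$ is well defined for every $\varphi\in C_b(\Omega)$. Moreover
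\begin{equation}\label{rem}
\int_\Omega H_nD\,dx\leqslant R_n(1),\qquad\limsup_{n\to\infty}|R_n(\varphi)|\leqslant C\int_\Omega|\varphi|\,d|\mu_s| .
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{fin}
\nabla T_k(u),\ \nabla T_k(v)\in L^p(\{z>\e\})\qquad\text{for every }k>0,
\end{equation}
together with the first assertion and the first inequality. If $f\equiv0$, then \eqref{fin} is obvious and $S(z)H_n\in W^{1,p}_0(\Omega)$. By density \eqref{R1} extends to $\varphi\in W^{1,p}_0(\Omega)\cap L^\infty(\Omega)$, so that \eqref{id} holds with $\varphi\equiv1$.

Otherwise $u,v>0$ and $\{z>\e\}\subset\{u>\e\}$. The function $\eta:=T_1((2u/\e-1)^+)$ belongs to $W^{1,p}_0(\Omega)$ and equals $1$ on $\{u>\e\}$. Take $\eta_i\in C^1_c(\Omega)$ with $0\leqslant\eta_i\leqslant1$ and $\eta_i\to\eta$ in $W^{1,p}_0(\Omega)$ and a.e. Since the data are nonnegative, the test function $(2-v)^+\eta_i^p$ in the equation for $v$ gives
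\[
\int_{\{v<2\}}|\nabla v|^p\eta_i^p\,dx\leqslant C\int_\Omega|\nabla\eta_i|^pdx .
\]
Fatou's lemma and Remark \ref{bc} yield \eqref{fin}. Consequently $S(z)H_n\in W^{1,p}(\Omega)$, and this function belongs to $W^{1,p}_0(\Omega)$ because it lies between $0$ and $\eta$. We now take $\varphi=\eta_i$ in \eqref{id}. We have $S(z)F\leqslant0$, $H_nS(z)J\in L^{p'}(\Omega)$, and $\nabla\eta=0$ a.e. in $\{z>\e\}$. Letting $i\to\infty$ we obtain the first inequality in \eqref{rem}.

In both cases, by \eqref{LL} and Young's inequality,
\[
|R_n(\varphi)|\leqslant\frac Cn\int_{\{z>\e\}}\big(|\nabla T_{2n}(u)|^p+|\nabla T_{2n}(v)|^p\big)|\varphi|\,dx .
\]
By \eqref{fin}, the contribution of $\nabla T_1(u)$ and $\nabla T_1(v)$ tends to zero. Summing \eqref{R2} over the dyadic levels between $1$ and $2n$ we obtain the second inequality.
\end{proof}

We come to the main point, which is the only place where \eqref{cond} is needed.

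\begin{proposition}\label{nodefect}
If \eqref{cond} holds, then $R_n(\varphi)\to0$ for every $\varphi\in C^1_c(\Omega)$.
\end{proposition}

\begin{proof}
By \eqref{id}, \eqref{rem} and monotone convergence, $D\in L^1_{loc}(\Omega)$. Hence $R_n(\varphi)$ converges to
\[
R(\varphi):=\int_\Omega\big(D\varphi+S(z)J\cdot\nabla\varphi-S(z)F\varphi\big)\,dx .
\]
By \eqref{rem}, $R(\varphi)=\int\varphi\,\ell\,d\omega$ for a bounded Borel function $\ell$ with $|\ell|\,\omega\leqslant C|\mu_s|$. We have to prove that $\ell=0$ a.e. with respect to $|\mu_s|$.

Define $\sigma>0$ by $\kappa^{-\sigma/(p-1)}=\frac32$. For $|\mu_s|$-a.e. center $x$ the following hold, as $r\to0$:
\begin{itemize}
\item[(a)] $\Theta(r)\to0$;
\item[(b)] $\limsup r^{-\sigma}\Theta(r)=\infty$;
\item[(c)] $\int_{B_r}|\ell-\ell(x)|\,d\omega+\int_{B_r}(D+|F|)\,dy=o(\omega(B_r))$.
\end{itemize}
Indeed, by the density theorem \cite[Theorem 6.9]{Ma}, the set where $\limsup\Theta>t>0$ has locally finite $\Hs^{N-p}$ measure, so (a) follows from \eqref{cond}. The measure $\mu_s$ is concentrated on a set of zero $p$-capacity, which is $\Hs^{N-p+\sigma}$-negligible \cite[Chapter 2]{HKM}. The same density theorem then gives (b). Finally (c) follows from the differentiation theorem for Radon measures, since $\mu_s$ is singular with respect to the Lebesgue measure.

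Fix such a point $x$ and a ball $B_{r_0}\Subset\Omega$ centered at $x$. We choose $r_j\in[1/j,r_0]$ at which $r^{-\sigma}\Theta(r)$ is at least one half of its supremum on this interval. By (b) we have $r_j\to0$ and, for large $j$,
\begin{equation}\label{good}
r_j^\sigma\leqslant\Theta(r_j),\qquad\Theta(r)\leqslant2(r/r_j)^\sigma\Theta(r_j)\quad\text{for }r_j\leqslant r\leqslant r_0 .
\end{equation}
In particular $\omega(B_{4r_j})\leqslant C\omega(B_{r_j})$. We iterate \eqref{osc} along the radii $4r_j\kappa^{-i}$, $0\leqslant i\leqslant m$, where the last one lies in $(\kappa r_0,r_0]$. Since $2^{-m}\leqslant Cr_j^{\sigma/(p-1)}$, by \eqref{good} we get
\[
\E_u(4r_j)+\E_v(4r_j)\leqslant C2^{-m}+C\sum_{i=1}^m2^{-i}\Big(\frac32\Big)^i\Theta(r_j)^{\frac1{p-1}}\leqslant C\,\Theta(r_j)^{\frac1{p-1}},
\]
with $C$ independent of $j$.

This has two consequences. First, by \eqref{grad},
\[
\Big(\frac1{|B_{2r_j}|}\int_{B_{2r_j}}|J|^{1+\tau}\Big)^{\frac1{1+\tau}}\leqslant Cr_j^{1-p}\Theta(r_j)=Cr_j^{1-N}\omega(B_{r_j}).
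\]
Second, by (a), $\E_u(4r_j)$ and $\E_v(4r_j)$ tend to zero. Since $S$ is bounded and Lipschitz, there are constants $c_j\in[0,1]$ such that the mean of $|S(z)-c_j|^q$ on $B_{2r_j}$ tends to zero for every $0<q<\infty$.

Let $\varphi_j\in C^1_c(B_{2r_j})$ satisfy $0\leqslant\varphi_j\leqslant1$, $\varphi_j=1$ on $B_{r_j}$ and $|\nabla\varphi_j|\leqslant2/r_j$. The two solutions have the same datum $\mu$, hence $-\dv J=F$. Therefore, by H\"older's inequality and (c),
\[
\int S(z)J\cdot\nabla\varphi_j=\int(S(z)-c_j)J\cdot\nabla\varphi_j+c_j\int F\varphi_j=o(\omega(B_{r_j})).
\]
Using (c) again, $R(\varphi_j)=o(\omega(B_{r_j}))$. On the other hand
\[
R(\varphi_j)=\ell(x)\int\varphi_j\,d\omega+o(\omega(B_{r_j})),\qquad\int\varphi_j\,d\omega\geqslant\omega(B_{r_j}).
\]
Thus $\ell(x)=0$.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{unique}}]
Let $\varphi\in C^1_c(\Omega)$ with $0\leqslant\varphi\leqslant1$. Writing $R_n(1)=R_n(\varphi)+R_n(1-\varphi)$, by Lemma \ref{bdry} and Proposition \ref{nodefect} we get
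\[
\int_\Omega D\,dx\leqslant C\int_\Omega(1-\varphi)\,d|\mu_s| .
\]
Letting $\varphi\uparrow1$ we find $D=0$, and so $S'(z)\nabla z=0$ a.e. by strict monotonicity. Poincar\'e's inequality for $S(z)H_n$ and \eqref{R2} now give
\[
\int_\Omega|S(z)H_n|^pdx\leqslant C\int_\Omega|\nabla H_n|^pdx\leqslant Cn^{1-p}\longrightarrow0 .
\]
Hence $u\leqslant v+\e$ a.e. in $\Omega$. Since $\e$ is arbitrary and $u,v$ can be exchanged, $u=v$.
\end{proof}

\begin{remark}
As in \cite{CS}, uniqueness implies symmetry: under \eqref{cond}, the solution is invariant under every isometry that preserves $\Omega$, $a$, $f$ and $\mu$. This too fails for general measures. In Theorem \ref{main} (i) with $f\equiv1$ the problem is rotation invariant, while by \eqref{prof} the solutions with nonconstant $g$ are not radial.
\end{remark}

\section{Nonuniqueness in dimension $N-p$}\label{s4}

Here we first construct the two solutions and their fluxes. The field is then provided by the following lemma.

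\begin{lemma}\label{interp}
Let $\xi_0,\sigma,\zeta,J$ be measurable vector fields in $\Omega$ such that, for some constants $c,C>0$ and a.e. in $\Omega$,
\[
\sigma\cdot\xi_0\geqslant c|\xi_0|^p,\qquad|\sigma|+|J|\leqslant C|\xi_0|^{p-1},\qquad|\zeta|\leqslant C|\xi_0|,\qquad J\cdot\zeta>0 .
\]
Then, for every small $\eta>0$, there is a variational Leray--Lions field with
\[
a(x,\xi_0)=\sigma,\qquad a(x,\xi_0+\eta\zeta)=\sigma+\eta J\qquad\text{a.e. in }\Omega .
\]
\end{lemma}

\begin{proof}
We work at a fixed $x$; all the formulas below depend measurably on it. We have $\xi_0\neq0$, and by scaling we may assume that $|\xi_0|=1$. Let $\xi_1:=\xi_0+\eta\zeta$. Let $\delta$ be the largest number of the form $2^{-i}\eta$, $i\geqslant0$, for which
\[
\sigma_0:=\sigma-\delta A(\xi_0),\qquad\sigma_1:=\sigma+\eta J-\delta A(\xi_1)
\]
satisfy $q:=(\sigma_1-\sigma_0)\cdot(\xi_1-\xi_0)>0$. With $\Psi(t):=\int_0^tT_1(s^+)\,ds$ we set
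\[
G(\xi):=\sigma_0\cdot\Big(\xi-\frac{\xi_0}2\Big)+q\,\Psi\Big(\frac{(\sigma_1-\sigma_0)\cdot(\xi-\xi_0)}q\Big).
\]
This function is convex and $C^1$, with $DG(\xi_i)=\sigma_i$. It satisfies $|DG-\sigma|\leqslant C'\eta$ and $|G(\xi_0)-\frac12\sigma\cdot\xi_0|\leqslant C'\eta$, where $C'$ depends only on $p,c,C$. So, for $\eta$ small independently of $x$, we have $G(0)\leqslant-c/3$, $G(\xi_i)\geqslant c/3$ and $|\xi_1|\leqslant2$. Let
\[
P(\xi):=2^{-p-3}c|\xi|^p,\qquad G_1:=P+\frac c8\,\Psi\Big(\frac8c(G-P)\Big).
\]
Then $G_1$ is convex, because it is a convex nondecreasing function of the pair $(P,G)$. Its gradient is a convex combination of $DP$ and $DG$. It equals $\sigma_i$ at $\xi_i$, and it equals $DP$ outside $\{G>P\}$. On $\{G>P\}$, $|\xi|$ lies between two positive constants depending only on $p,c,C$, and $DG\cdot\xi\geqslant G(\xi)-G(0)\geqslant c/3$. Hence $a:=DG_1+\delta A$ satisfies \eqref{LL} with constants independent of $x$, and it takes the required values.
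\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{sharp}}]
We will find $\Omega$, $E$, $\mu$ as in the statement, together with functions $u,z$ and integrable vector fields $\sigma,J$, with the following properties. The functions $u,z$ are locally Lipschitz in $\overline\Omega\setminus E$, $u$ is positive in $\Omega$, vanishes on $\partial\Omega$ and tends to infinity at $E$, and $|z|\leqslant u$. Moreover
\[
-\dv\sigma=\mu,\qquad\dv J=0\qquad\text{in }\Omega,
\]
and the assumptions of Lemma \ref{interp} hold with $\xi_0=\nabla u$ and $\zeta=\nabla z$. Then, by Lemmas \ref{interp} and \ref{ren}, $u$ and $u+\eta z$ are distinct renormalized solutions to the same problem.

If $p=N$ it suffices to take, in $B$,
\[
u=-\log|x|,\qquad\sigma=-\frac x{|x|^N},\qquad z=\frac{x_1}{|x|}-x_1,\qquad J=\frac{x_1}{|x|}\,\sigma .
\]

Let now $p<N$. Let $n$ be the integer part of $p$ and $s:=n+1-p\in(0,1]$. We work in $M:=\T^{N-n}\times\{y\in\R^n:|y|<1\}$, where $\T=\R/\mathbb Z$. The torus $\T^{N-n}$ embeds as a hypersurface in $\R^{N-n+1}\subset\R^N$, and a closed tubular neighborhood $\overline\Omega$ of it in $\R^N$ is diffeomorphic to $\overline M$. All the properties above pass from $M$ to $\Omega$, if $\sigma$ and $J$ are transported by the Piola transform. We write $r=|y|$, and we denote by $t$ the first coordinate of the torus. Nothing will depend on its remaining coordinates $t'$.

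\emph{Step 1: the set $E$ and the function $u$.} Let $K\subset[0,\frac12]\subset\T$ be the symmetric Cantor set obtained by keeping, at each step, the two end intervals of relative length $2^{-1/s}$. Thus $K=[0,\frac12]$ if $s=1$. Let $\mathfrak m$ be its natural probability measure. We set
\[
E:=K\times\T^{N-n-1}\times\{0\},\qquad\mu:=|S^{n-1}|\,\mathfrak m\otimes dt'\otimes\delta_0,
\]
with $|S^0|=2$. Since $s+N-n-1=N-p$, small balls of radius $\delta$ centered on $E$ have measure comparable to $\delta^{N-p}$. Hence $\mu$ is comparable to $\Hs^{N-p}|_E$.

Let $d(t):=\operatorname{dist}(t,K)\leqslant\frac14$. The set $K_r:=\{d<r\}$ is either the whole of $\T$ or a union of arcs of equal length, and $|K_r|\approx r^{1-s}$. We define
\[
\rho:=\max\Big\{r,\frac{r+d}2\Big\},\qquad u:=-\log\rho .
\]
Then $|\nabla u|\approx1/\rho$ a.e. Also $|\{\rho<\delta\}|\leqslant C\delta^p$, so that $\rho^{1-p}$ is integrable.

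\emph{Step 2: the flux $\sigma$.} We use two divergence free fields in the variables $(t,r)$, $r>0$. The first one, $X$, vanishes in $\{r<d\}$ and equals $(0,-1)$ for $r>\frac14$. On an arc of $K_r$ with center $t_0$ and half-length $l+r$, it is given by
\[
X:=-\frac1{|K_r|}\Big(\frac{t-t_0}{l+r},\,1\Big).
\]
Between two consecutive heights at which arcs merge, $t_0$ and $l$ are constant and $|K_r|$ is proportional to $l+r$. So $X$ is divergence free there, and it is tangent to $\{r=d\}$. Its second component is continuous across the merging heights. Hence $\dv X=0$.

The second field is $Y:=(\partial_r\psi,-\partial_t\psi)$. Here $\psi=0$ for $t\in K$ while, on a component of $\T\setminus K$ with center $t_1$,
\[
\psi(t,r):=T_r(t-t_1)\;r^{n-1}d^{1-p}\,h_1(r/d).
\]
The function $\psi$ is locally Lipschitz in $\{r>0\}$ and vanishes for $r\geqslant2d$. Since $|T_r|\leqslant r$, we have $|\psi|\leqslant Cr^s$ and $|Y|\leqslant Cr^{n-1}\rho^{1-p}$. Where $r<d$ and $t>t_1$ we have $(\partial_t+\partial_r)T_r(t-t_1)=1$, and $r^{n-1}d^{1-p}$ is nondecreasing in both variables. Therefore
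\[
-Y\cdot\nabla\rho=\tfrac12(\partial_r\psi+\partial_t\psi)\geqslant\tfrac12r^{n-1}d^{1-p}.
\]
By reflection, the same lower bound for $-Y\cdot\nabla\rho$ holds where $r<d$ and $t<t_1$.

To a field $Z=(Z_1,Z_2)$ we associate $\widehat Z:=r^{1-n}(Z_1e_t+Z_2\,y/r)$ in $M$. It is divergence free in $\{y\neq0\}$ whenever $Z$ is divergence free. In $\{r>d\}$ we have $\rho=r$ and
\[
|\widehat X|\approx-\widehat X\cdot\nabla\rho=\frac{r^{1-n}}{|K_r|}\approx r^{1-p}.
\]
Consequently, for a small $\e\in(0,1)$, the field $\sigma:=\widehat X+\e\widehat Y$ satisfies
\[
\sigma\cdot\nabla u\geqslant c\rho^{-p},\qquad|\sigma|\leqslant C\rho^{1-p}\qquad\text{a.e. in }M .
\]
To compute the divergence in $M$, we integrate by parts in $\{r>\delta\}$ and let $\delta\to0$. The normalized Lebesgue measures on $K_\delta$ converge weakly to $\mathfrak m$, so that $-\dv\widehat X=\mu$. The boundary term for $\widehat Y$ is $O(\delta^s)$, after an integration by parts in $t$. Hence $-\dv\sigma=\mu$.

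\emph{Step 3: the perturbation.} Let $\theta_1:=y_1/r$, let $e$ be the unit vector of the $y_1$-axis, and set
\[
z:=y_1\Big(\frac1{\max\{r,d\}}-1\Big),\qquad J:=\theta_1\widehat X+\tfrac12e .
\]
Then $|z|\leqslant1-\max\{r,d\}\leqslant1-\rho\leqslant u$, $|\nabla z|\leqslant C/\rho$ and $|J|\leqslant C\rho^{1-p}$. The function $\theta_1$ is constant along $\widehat X$ and has zero mean on $S^{n-1}$. So the same integration by parts gives $\dv J=0$ in $M$.

It remains to check the sign of $J\cdot\nabla z$. In $\{r<d\}$ we have $J\cdot\nabla z=\frac12(\frac1d-1)>0$. In $\{r>d\}$ we have $z=\theta_1(1-r)$, and
\[
J\cdot\nabla z=\theta_1^2\,\frac{r^{1-n}}{|K_r|}+\frac12\Big(\frac{1-\theta_1^2}r-1\Big)\geqslant\frac{\theta_1^2}2 ,
\]
which is positive a.e. This completes the proof.
\end{proof}

\end{document}
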